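\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\bbR}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bul}[1]{\par\medskip\noindent\textbf{$\bullet$ #1}\\}
\allowdisplaybreaks

\title{\large\textbf{The Osgood Threshold for Uniqueness of Two-Dimensional Euler Flows\\ in Yudovich and Generalized Mean Oscillation Spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Yudovich's 1995 uniqueness criterion for the two-dimensional Euler equations is necessary as well as sufficient. If $\Theta$ is nondecreasing and $\int^\infty \mathrm dp/(p\Theta(p))<\infty$, then some compactly supported vorticity with $\|\omega_0\|_{L^p}\le C\Theta(p)$ gives rise to a continuum of solutions of the unforced equations, all obeying the same bound. This includes $\Theta(p)=(\log p)^{1+\varepsilon}$, whereas earlier examples required $\int^\infty \mathrm dp/\Theta(p)<\infty$. Consequently, the Osgood condition in the uniqueness theorem of In, Kim, Kim and Lee characterizes the spaces $\MO^\varphi$, with $\varphi$ nonincreasing, in which Euler flows are unique. We also show that for the Euler, $\alpha$-SQG and SQG equations it suffices for uniqueness that one solution has an Osgood velocity. The construction passes a perturbation from small to large scales through weak waves of vorticity, which amplify it while a logarithmically large strain stretches them and brings them back.
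\end{abstract}

\section{Introduction}
\subsection{The Euler Equations with Unbounded Vorticity}
We study the Cauchy problem for the unforced Euler equations on $\bbR^2$, with points written $z=(x,y)$:
\begin{equation}\label{E}\tag{E}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(z)=\frac{(-y,x)}{2\pi|z|^2},\qquad \omega|_{t=0}=\omega_0 .
\end{equation}

Yudovich proved uniqueness for bounded vorticity \cite{Y63}. He later allowed $\|\omega\|_{L^p}\le C\Theta(p)$ for all large $p$, provided that
\begin{equation}\label{BY}\tag{$\mathrm B_{\mathrm{Yud}}$}
\int^\infty\frac{\ud p}{p\,\Theta(p)}=\infty ;
\end{equation}
see \cite{Y95}. Vishik \cite{V99} obtained a Besov version. Recently In, Kim, Kim and Lee \cite{IKKL} proved uniqueness in generalized mean oscillation spaces for a large family of active scalar equations. Each of these criteria ensures that the velocity has an Osgood modulus of continuity, and the authors of \cite{IKKL} suggest that this is the natural threshold. For linear transport it is known to be the threshold \cite{CK,LLT}.

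For \eqref{E}, nonuniqueness with $L^p$ vorticity was first obtained with a force, by Vishik \cite{V18}. Unforced examples were found in 2026 by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZa}. The $L^p$ norms grow exponentially in \cite{Coi} and like $p^{4+\varepsilon}$ in \cite{Choi}. The best result we know is that of Hou, Qin, Song and Zhang \cite{HQSZb}, who prove nonuniqueness whenever $\int^\infty\ud p/\Theta(p)<\infty$, for instance for $\Theta(p)=p(\log p)^{1+\varepsilon}$. They show that this condition cannot be weakened for stationary arrays of neutral vortices, and they state the sharpness of \eqref{BY} as an open problem. Thus the whole range between $(\log p)^{1+\varepsilon}$ and $p\log p$ was undecided.

In this paper we settle this range. Uniqueness fails as soon as \eqref{BY} does, and for the Euler equations the theorem of \cite{IKKL} becomes an equivalence.

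\subsection{Preliminaries}\label{sec:pre}
\bul{Function Spaces.}
Weak solutions are understood in the sense of distributions. For nondecreasing $\Theta:[p_0,\infty)\to(0,\infty)$, the Yudovich space $Y^\Theta$ has norm $\|f\|_{L^1}+\sup_{p\ge p_0}\|f\|_{L^p}/\Theta(p)$. As in \cite{IKKL}, let $\varphi:(0,10]\to(0,\infty)$ be doubling, with $\varphi(r)\le C_\varepsilon r^{-\varepsilon}$ for each $\varepsilon>0$. A function belongs to $\MO^\varphi$ if its mean oscillation on every disc of radius $r\le10$ is at most $C\varphi(r)$. For \eqref{E}, Theorem 1 of \cite{IKKL} gives uniqueness in $L^\infty([0,T];\MO^\varphi\cap L^1)$ provided that
\begin{equation}\label{B}\tag{B}
\int_0^1\frac{\ud r}{\mu_\varphi(r)}=\infty,\qquad \mu_\varphi(r):=\int_0^r\varphi(\ell)\ud\ell+r\int_r^1\frac{\varphi(\ell)}{\ell}\ud\ell .
\end{equation}

\bul{Logarithmic Coordinates.}
All vorticities in the construction are odd in $x$ and in $y$. We describe them on the first quadrant, and single integrals are taken over this quadrant. Put
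\[
Z=(\log x,\log y),\qquad \sigma=-\tfrac12\log(xy),\qquad \beta=\tfrac12\log\tfrac xy,\qquad s=\sigma-|\beta|=-\log\max(x,y).
\]
We call $\sigma$ the \emph{level} and $s$ the \emph{depth}. If $u=K*f$, we write $V[f]=(u_1/x,u_2/y)$, so that particles move by $\dot Z=V$. Gradients and H\"older norms of $V$ and of vorticities refer to the variable $Z$, and $D_x=x\partial_x$, $D_y=y\partial_y$.

\bul{Scales and Times.}
Assume that \eqref{BY} fails, and extend $\Theta$ to $[1,p_0]$ by a constant. We fix $\delta=10^{-3}$, then a small absolute constant $\eta\ll\delta$, and then a large integer $k_0$. Constants $C$ and those in $O(\cdot)$ are absolute, $C_\eta$ may depend on $\eta$, and $o(1)\to0$ as $k_0\to\infty$. Set
\[
\gamma_r=(1+\eta)^r,\qquad d_k=\gamma_{k+1}-\gamma_k=\eta\gamma_k,\qquad \lambda_k=e^{d_k},\qquad a_k=\lambda_k^{-3/2+6\delta}.
\]
For bounded $r$ we have $\gamma_{k+r}=\gamma_k+(r+O(\eta))d_k$. Since $\sum1/\Theta(\gamma_k)<\infty$, the numbers
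$\Omega_k=\min_{0\le i\le k}2^{k-i}\min\{\Theta(\gamma_i),(i+1)^2\}$ satisfy
\begin{equation}\label{Om}
\Omega_k\le\Omega_{k+1}\le2\Omega_k,\qquad \Omega_k\le\min\{\Theta(\gamma_k),(k+1)^2\},\qquad \sum_k\Omega_k^{-1}<\infty .
\end{equation}
We can therefore define times $t_k<t_k^*<\tau_k<t_{k-1}$, tending to $0$ as $k\to\infty$, by
\[
t_k^*-t_k=\frac{4-\delta}{\eta\Omega_k},\qquad \tau_k-t_k^*=\frac1{3\eta\Omega_k},\qquad t_{k-1}-t_k^*=\frac3{2\eta\Omega_k}.
\]
In particular $t_{k_0-1}=o(1)$.

\bul{Components.}
Let $n>k_0$; all estimates will be uniform in $n$. For $k_0\le j\le n$ we use three \emph{components} of index $j$: a \emph{wave} $W_j$ and two \emph{layers} $N_j$, $P_j$. We add one more layer $P_{k_0-1}$. The nominal levels are
\[
\sigma_{W_j}=\gamma_j,\qquad \sigma_{N_j}=\gamma_{j-16/3},\qquad \sigma_{P_j}=\gamma_{j-20/3},
\]
so neighboring components are about $d_j/3$ apart. Put $I_k=[\tau_{k+1},\tau_k]$ for $k_0\le k<n$, together with $I_n=[t_n,\tau_n]$ and $I_{k_0-1}=[\tau_{k_0},t_{k_0-1}]$. During $I_k$, the \emph{live} components are the waves of index at most $k+1$ and the layers with $\sigma_c<\gamma_{k+3}$. The others are \emph{old}. The waves $W_k$, $W_{k+1}$ are \emph{active}, and the waves of smaller index are \emph{dormant}.

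\subsection{Main Results}
\begin{theorem}\label{T1}
Let $\Theta$ be nondecreasing with $\int^\infty\ud p/(p\Theta(p))<\infty$, and let $T>0$. There are a compactly supported $\omega_0\in Y^\Theta$ of mean zero and weak solutions $\omega^\theta\in L^\infty([0,\infty);Y^\Theta)$ of \eqref{E}, $\theta\in[-1,1]$, which have initial datum $\omega_0$ and are pairwise distinct on $[0,T]$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\varphi$ be nonincreasing and $T>0$. Weak solutions of \eqref{E} in $L^\infty([0,T];\MO^\varphi\cap L^1)$ are unique for every initial datum if and only if \eqref{B} holds.
\end{theorem}

\bul{Two-dimensional Euler equations.}
Together with \cite{Y95} (see also \cite{IKKL} for the plane), Theorem \ref{T1} shows that $Y^\Theta$ is a uniqueness class exactly when \eqref{BY} holds. For example, uniqueness holds for $\Theta(p)=\log p$ and fails for $\Theta(p)=(\log p)^{1+\varepsilon}$. Likewise, it holds for $\varphi(r)\simeq\log\log(1/r)$ and fails for $\varphi(r)\simeq(\log\log(1/r))^{1+\varepsilon}$. Our solutions have velocities in $L^\infty_tW^{1,p}$, so they are renormalized \cite{DL} and conserve every $L^p$ norm of the vorticity with $p<\infty$.

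\bul{$\alpha$-SQG and SQG equations.}
We do not prove that the Osgood condition is necessary for the other equations treated in \cite{IKKL}. For the following family, however, the hypotheses of the uniqueness theorem can be weakened. No mean oscillation bound is needed, and only one solution has to be regular.

\begin{theorem}\label{T3}
Let $0\le\alpha\le1$, and let $q_1,q_2\in L^\infty([0,T];L^1\cap L^3)$ be weak solutions of $\partial_tq+u\cdot\nabla q=0$, $u=-\nabla^\perp(-\Delta)^{-1+\alpha/2}q$, with the same initial datum. Suppose that the velocity of $q_1$ has, uniformly in time, a nondecreasing modulus of continuity $\mu$ with $\int_0^1\ud r/\mu(r)=\infty$. Then $q_1=q_2$.
\end{theorem}

This is a short variant of the energy method of \cite{Y63,Y95}, and we prove it in the Appendix.

\subsection{Proof of the Main Theorems and Idea of Proofs}
Theorem \ref{T1} follows from two propositions. The first provides a reference flow, from which components are deleted when they become old. Fix $0\le g\in C_c^\infty(1,2)$, $g\not\equiv0$, with $|g|,|g'|\le1$.

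\begin{proposition}\label{P1}
There are vorticities $\omega_c$, one for each component, such that each live $\omega_c$ is transported on $[t_n,t_{k_0-1}]$ by the velocity of the sum of all live components. If $c$ has index $j$, the following hold while $c$ is live.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} $\omega_c$ is supported in $|\sigma-\sigma_c|\le2\eta d_j$, $s\ge\gamma_{k_0}/2$. Layers satisfy $|\omega_c|\le7\Omega_j$ and $\|\nabla\omega_c\|_{C^{1/2}}\le\gamma_j^{-1/2}$.
\item\label{R2} With $\ell_j=e^{-\gamma_j}\lambda_j^{-4}$, $L_j=e^{-\gamma_j}\lambda_j^4$ for $j<n$, and $\ell_n=e^{-\gamma_n}\lambda_n^{-3}$, $L_n=e^{-\gamma_n}\lambda_n^{3}$,
\[
\omega_{W_j}(t_j^*)=a_j\,g(x/\ell_j)\,g(y/L_j)\cos(y/\ell_j)\quad(j<n),\qquad \omega_{W_n}(\tau_n)=a_n\,g'(x/\ell_n)\,g(y/L_n).
\]
\item\label{R3} Layers are supported in $\beta\ge-(\frac13+O(\eta))d_j$, and during $I_k$ in $s\le\sigma_{N_k}+O(\eta d_k)$.
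\item\label{R4} On $W_j$, the quantity $\beta/d_j$ is within $O(\eta)$ of a function of time. This function has values in $[-\frac{14}3,-\frac92-\delta]$ before $t^*_{j+1}$, and afterwards it is piecewise affine with the values
\[
\begin{array}{cccccccc}
t_{j+1}^*&\tau_{j+1}&t_j&t_j^*&\tau_j&t_{j-1}&t_{j-1}^*&\tau_{j-1}\\\hline
-\frac92-\delta&-\frac72-\delta&-\delta&-4&-3&\frac12&-\frac72+\delta&-\frac52+\delta
\end{array}
\]
While $W_j$ is dormant, its particles satisfy $\dot\beta\ge-C_\eta\gamma_j^{1/2}$.
\end{enumerate}
\end{proposition}

For small $\varsigma$, let $\tilde\omega$ be the bounded solution of \eqref{E} whose value at time $\tau_n$ is $\sum_c\omega_c(\tau_n)$, with $W_n$ translated by $(\varsigma\ell_n,0)$. Nothing is deleted from $\tilde\omega$, and we write $\tilde\omega_c$ for its transported components. A particle of a live component has positions $Z$ and $\tilde Z$ in the two flows. We set $\zeta=\tilde Z-Z$, and for a wave
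\[
m=\sup\Big(|\zeta_1|+\frac yx|\zeta_2|\Big),\qquad Q_j=\int(\tilde\omega_{W_j}-\omega_{W_j})\,xy,\qquad J_j=\int(\tilde\omega_{W_j}-\omega_{W_j})\,x^3y,
\]
where the supremum is over its particles. The \emph{signal} at step $k$ is
\[
\theta_k=J_k(\tau_k)\big/\big(a_ke^{-6\gamma_k}\lambda_k^{-17/2}\big).
\]
On $I_k$ we use the weights $\varpi_c=e^{-3.9(\gamma_k-\sigma_c)_+}$. Let $E_k(t)$ be the maximum of $\sup|\zeta|/\varpi_c$ over the live layers $c$, and of $\lambda_j^4m/\varpi_{W_j}$ over the dormant waves $W_j$. We say that $(\mathrm S_k)$ holds if, at time $\tau_k$:
\begin{enumerate}[label=(\roman*)]
\item $E_k\le\lambda_k^{-1}$;
\item $W_k$ satisfies $m\le\lambda_k^{-5/2+7\delta}$ and $|Q_k|\le a_ke^{-4\gamma_k}\lambda_k^{-3.9}$;
\item $\tilde\omega_{W_j}$ is supported in $\sigma\ge\gamma_{k+1-\delta}$ for $j>k$, and $\tilde\omega_c$ is supported in $\sigma\ge\gamma_{k+2}$ for the layers with $\sigma_c>\gamma_{k+2}$.
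\end{enumerate}

\begin{proposition}\label{P2}
For $k_0\le k<n$ there is $G_k\ge2$, independent of $\varsigma$, with the following property. If $(\mathrm S_{k+1})$ holds and $|\theta_{k+1}|\le1$, then $(\mathrm S_k)$ holds and $|\theta_k-G_k\theta_{k+1}|\le1$.
\end{proposition}

\bul{Proof of Main Theorems.}
\begin{proof}[Proof of Theorem \ref{T1}]
Take $k_0$ so large that also $\tau_{k_0}<T$. Since $\int g'=0$ and $\int x^2g'<0$, we have $Q_n(\tau_n)=0$ and $\theta_n=-c_0\lambda_n^{5/2}\varsigma(1+O(\varsigma))$ with $c_0>0$. Hence there is a compact interval of parameters $|\varsigma|\le C\lambda_n^{-5/2}$ on which $(\mathrm S_n)$ holds and $\theta_n$ has range $[-1,1]$.

Each $\theta_k$ is continuous in $\varsigma$, by the stability of bounded solutions. Suppose that on some interval $(\mathrm S_{k+1})$ holds and $\theta_{k+1}$ has range $[-1,1]$. By Proposition \ref{P2}, $(\mathrm S_k)$ holds there and the range of $\theta_k$ contains $[-1,1]$. On a subinterval the range is exactly $[-1,1]$. By induction, for each $\theta\in[-1,1]$ there is a solution $\tilde\omega^{n,\theta}$ satisfying $(\mathrm S_{k_0})$ and $\theta_{k_0}=\theta$.

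The components are disjoint. Those of index $j$ are bounded by $7\Omega_j$ and have area at most $e^{-\gamma_j}$. If $\gamma_i\le p<\gamma_{i+1}$, then $\Omega_j\le2^{(j-i)_+}\Theta(p)$ by \eqref{Om}, and therefore
\[
\|\tilde\omega^{n,\theta}(t)\|_{L^p}\le C_\eta\sup_j\Omega_je^{-\gamma_j/(2p)}\le C_\eta\Theta(p).
\]
In particular the velocities are uniformly bounded and H\"older continuous. The supports lie in the unit disc up to time $\tau_{k_0}$.

Let $\psi$ be $x^3y$ times a function of $\sigma$ which equals $1$ for $|\sigma-\gamma_{k_0}|\le d_{k_0}/10$ and vanishes for $|\sigma-\gamma_{k_0}|\ge d_{k_0}/5$. By \ref{R1} and $(\mathrm S_{k_0})$, it detects only $W_{k_0}$. Thus
\begin{equation}\label{obs}
\int\tilde\omega^{n,\theta}(\tau_{k_0})\,\psi=\kappa_n+\theta\,a_{k_0}e^{-6\gamma_{k_0}}\lambda_{k_0}^{-17/2},
\end{equation}
where $\kappa_n$ is bounded and independent of $\theta$. Pass to a subsequence along which $\kappa_n$ converges and $\sum_c\omega_c(\tau_n)\rightharpoonup\omega_0$ in $L^2$. As $\|\omega_{W_n}\|_{L^2}\to0$, we have $\tilde\omega^{n,\theta}(\tau_n)\rightharpoonup\omega_0$ for every $\theta$.

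For each $\theta$, a further subsequence of $\tilde\omega^{n,\theta}(\tau_n+\cdot)$ converges weakly in $L^2$, locally uniformly in time, and the velocities converge locally uniformly. The limit $\omega^\theta\in L^\infty([0,\infty);Y^\Theta)$ is a weakly continuous weak solution with datum $\omega_0$. Since $\tau_n\to0$, the identity \eqref{obs} passes to the limit and separates these solutions at time $\tau_{k_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Sufficiency is \cite[Theorem 1]{IKKL}. Suppose that \eqref{B} fails, and put $\Theta(p)=\varphi(e^{-p})$. This function is nondecreasing and at most $Me^{p/2}$ for some $M$. For $p\ge1$,
\[
e^p\mu_\varphi(e^{-p})=\int_0^p\Theta+\int_0^\infty\Theta(p+v)e^{-v}\ud v\le p\Theta(p)+\Theta(2p)+2M\le M'p\,\Theta(2p).
\]
So \eqref{BY} fails. H\"older's inequality with $p=\log(1/r)$ bounds the mean oscillation of $f$ on discs of radius $r\le1/e$ by $2e^2\varphi(r)\|f\|_{Y^\Theta}$. Larger discs are handled by the $L^1$ norm. Hence $Y^\Theta\subset\MO^\varphi\cap L^1$, and Theorem \ref{T1} applies.
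\end{proof}

\bul{Ideas of Proof.}
The outer scheme is that of \cite{Choi,Coi,HQSZa,HQSZb}: seed a finite cascade at its finest scale and pass to the limit. In those works the perturbation grows through the instability of a vortex, at a rate comparable to its vorticity $\Omega$. A step at scale $e^{-\gamma}$ then takes time $\gamma/\Omega$. To reach \eqref{BY}, the step must take time $1/\Omega$.

Vorticity of size $\Omega$ spread over $\gamma$ scales produces a strain of size $\gamma\Omega$, as in the example of Bahouri and Chemin \cite{BC}. Our layers produce such strains, with alternating signs. We compute them by a version of the lemma of Kiselev and \v Sver\'ak \cite{KS}. The layers vary slowly in $Z$, so they do not amplify perturbations significantly.

The amplification is done by the weak waves, through the mechanism of Orr \cite{Orr}. Near time $t_k$, the wave $W_{k+1}$ shears the nearly round wave $W_k$ slightly. The strain then stretches $W_k$ until its wavelength equals its width, and this multiplies the tilt of its crests by $\lambda_k^8$. The tilted wave has a Reynolds stress of definite sign, which changes the moment $J_k$. When the strain is reversed, this moment shears $W_{k-1}$.

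The unperturbed components disturb one another far more than the signal does. We avoid estimating these disturbances by prescribing each component at the time when it is used, and solving the resulting two-sided problem with a fixed point theorem.

\subsection*{Organization of the paper}
Section \ref{sec2} contains two estimates for the Biot--Savart law and the proof of Proposition \ref{P1}. Section \ref{sec3} proves Proposition \ref{P2}. Theorem \ref{T3} is proved in the Appendix.

\section{Proof of Proposition \ref{P1}}\label{sec2}
Identify $z$ with $x+iy$, and write $w=z^2=p+ih$, so that $h=2e^{-2\sigma}$. Primes refer to a second point $z'$. We have
\[
\mathrm dz=\frac{\ud p\ud h}{4|w|},\qquad \frac h{|w|^2}\ud z=\sech^2(2\beta)\ud\sigma\ud\beta .
\]
Put $R=(|w|+|w'|)/|w-w'|$. We call $z,z'$ \emph{separated} if $R\le100$. This holds if their depths differ by at least $1$, or if $\beta\ge-1$ and $\beta'\le-3$.

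\begin{lemma}\label{L1}
Let $f$ be bounded and supported in the unit disc, and let $u=K*f$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f$ is supported on levels in an interval $S$, then $|V[f](z)|\le C\|f\|_\infty(1+|S\cap(-\infty,\sigma]|)$.
\item If $f$ is supported on levels at least $\sigma+\Delta$, with $\Delta\ge0$, then $|u(z)|/\min(x,y)\le C\|f\|_\infty(1+\Delta)e^{-4\Delta}$.
\item $V[f](z)=\int\mathcal K(z,z')f(z')\ud z'$, where $\mathcal K(0,z')=\frac2\pi h'|w'|^{-2}(1,-1)$ and
\[
|\nabla^l_{Z,Z'}\mathcal K|\le Ch'(|w|+|w'|)^{-2}R^{4+l},\qquad l\le2 .
\]
For separated points, the bounds on $D_x\mathcal K$ and $D_y\mathcal K$ improve by the factors $x^2/(|w|+|w'|)$ and $y^2/(|w|+|w'|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Green's function of the quadrant is $\frac1{2\pi}\log(|w-w'|/|w-\bar w'|)$. With $\mathcal D=(w-w')(w-\bar w')$, differentiation gives
\begin{equation}\label{ker}
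u_2+iu_1=\frac{2iz}\pi\int\frac{h'f}{\mathcal D}\ud z',\qquad
\mathcal K=\frac{2h'}{\pi|\mathcal D|^2}\big(\re\mathcal D+4y^2(p-p'),\ -\re\mathcal D+4x^2(p-p')\big).
\end{equation}
Both $|\mathcal D|^2$ and the vector in parentheses are polynomials in $x^2,y^2,x'^2,y'^2$. Also $|w-\bar w'|\ge|w-w'|$ and $|\nabla_Zw|\le C|w|$. This proves (c).

For (a), \eqref{ker} gives $|\mathcal K|\le Ch'(|w|+|w'|)|w-w'|^{-1}|w-\bar w'|^{-2}$. We integrate first in $p'$. The regions $|w-w'|\le|w|/2$ and $|w-w'|\ge|w|/2$ contribute at most $C\|f\|_\infty$ times
\[
\int\frac{h'}{(h+h')^2}\log\Big(2+\frac{h+h'}{|h-h'|}\Big)\ud h'\qquad\text{and}\qquad\iint\frac{h'\ud p'\ud h'}{|w'|(|w|+|w'|)^2}.
\]
In both integrals, the range $h'\le2h$ gives $O(1)$, and the range $h'\ge2h$ gives at most $C\int\ud h'/h'$. This is (a).

For (b), let $h'\le h_0=he^{-2\Delta}$. The same splitting bounds $\int h'|\mathcal D|^{-1}\ud z'$ by $Ch_0^2/(h|w|)+Ch_0^2|w|^{-2}\log(2|w|/h_0)$. Multiply by $|z|/\min(x,y)\le2|w|/h$ and use $|w|\ge h$.
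\end{proof}

\begin{lemma}\label{L2}
Let $f$ have compact support in the open quadrant, and put
\[
M=\sup_{\beta=0}|f|+\|\nabla f\|_{C^{1/2}},\qquad \Gamma_f(s)=\frac2\pi\iint_{\sigma<s}f\sech^2(2\beta)\ud\beta\ud\sigma .
\]
Then $V=V[f]$ satisfies $|V-\Gamma_f(s)(1,-1)|+\|\nabla V\|_{C^{1/2}}\le CM$. Moreover $|D_xV_2|\le C(M+\|f\|_\infty)x/y$ for $x\le y$.
\end{lemma}
\begin{proof}
By scaling and symmetry we work near a point with $y=1\ge x$. Let $\Gamma=\Gamma_f(0)$, and write $u=\Gamma(x,-y)+\nabla^\perp\Psi$ with $\Delta\Psi=f$. Note that $|f|\le CM(1+|\beta|)$.

The part of $f$ in $|z'|\le10$ has $L^3$ norm at most $CM$, so it generates a velocity at most $CM$. For the rest of $f$ we replace $\mathcal K(z,z')$ by $\mathcal K(0,z')$, with total error $CM$. The regions $|z'|>10$ and $\sigma'<0$ differ, for each $\beta'$, by a $\sigma'$-interval of length $O(1+|\beta'|)$. Hence $|\nabla^\perp\Psi|\le CM$ on $|z|\le3$.

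On $|x|<2$, $\frac14<y<2$, the function $\partial_yf$ is bounded by $CM$. It is also $C^{1/2}$ in $y$, uniformly in $x$, with norm at most $CM$. Interior elliptic estimates bound $\partial_x\Psi$ in $C^{1/2}$ and $\partial_y\Psi$ in $C^{1,1/2}$ by $CM$, in the Cartesian variables.

The same $C^{1,1/2}$ bound holds for $\partial_y^2\Psi$. Indeed, let $v$ be $\partial_yf$ times a cutoff. The $y$-derivative of a Littlewood--Paley kernel has zero integral on each vertical line. So the $l$-th block of $\partial_yv$ is $O(M2^{l/2})$, and $\Delta^{-1}\partial_yv$ is locally $C^{1,1/2}$. It differs from $\partial_y^2\Psi$ by a bounded harmonic function.

Since $\partial_y\Psi$ and $\partial_y^2\Psi$ are odd in $x$, their quotients by $x$ are $C^{1/2}$. The lemma now follows from
\begin{gather*}
V-\Gamma(1,-1)=\Big(-\frac{\Psi_y}x,\frac{\Psi_x}y\Big),\qquad D_xV_1=\frac{\Psi_y}x-\Psi_{xy},\qquad D_yV_1=-\frac{y\Psi_{yy}}x,\\
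D_xV_2=\frac xy(f-\Psi_{yy}),\qquad D_yV_2=\Psi_{xy}-\frac{\Psi_x}y .\qedhere
\end{gather*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Fix $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1$ and $\int\phi=\pi/2$. For a layer $c$ of index $j$, put $\phi_c=\phi((\sigma-\sigma_c)/(\eta d_j))$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $j\ge k_0$, let $f_j(t)$ be smooth with
\[
f_j=1\ \text{ for }t\le t_j^*,\qquad f_j=3\Omega_j\ \text{ on }[t_j^*+\Omega_j^{-1},t_{j-1}-\Omega_j^{-1}],\qquad f_j=0\ \text{ for }t\ge t_{j-1}.
\]
We take $f_j$ monotone on the two remaining intervals, with $|f_j'|\le C\Omega_j^2$. Put $f_{k_0-1}\equiv1$.

\bul{The fixed point problem.}
Let $\mathcal A$ be the set of families $(\omega_c)$ which vanish when $c$ is old and satisfy, for almost every $t$, both \ref{R1} and the following conditions.
\begin{itemize}
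\item On $\beta=0$ we have $|\omega_{P_j}-f_j\phi_{P_j}|\le\gamma_j^{-1/2}$ and $|\omega_{N_j}+\nu_j\Omega_j\phi_{N_j}|\le\gamma_j^{-1/2}$ for some $\nu_j(t,\sigma)\in[0,1]$. Here $\nu_j=1$ on $[t_j,t_j^*]$, and $\nu_j=0$ outside $[t_j-40/\Omega_j,t_j^*+40/\Omega_j]$.
\item $|\omega_{W_j}|\le a_j$. A dormant $W_j$ is supported in $-5d_j\le\beta\le-3d_j$. During $I_k$, the active waves are supported in $s\ge\gamma_k-\frac92d_k$.
\end{itemize}
This set is convex and weak-$*$ compact in $L^\infty$. It is nonempty: take the waves to be zero and multiply the required diagonal values by $\chi(|\beta|/\eta d_j)$.

An element of $\mathcal A$ generates a log-Lipschitz velocity. We define a new family, constant along the trajectories of this velocity while live, as follows. The waves are given by \ref{R2}. The layer $N_j$ equals $-\Omega_j\phi_{N_j}\chi(|\beta|/4\eta d_j)$ at time $t_j$. The layer $P_{k_0-1}$ equals $\phi_{P_{k_0-1}}\chi(|\beta|/\eta d_{k_0-1})$ at time $t_n$. For $j\ge k_0$, the value of $P_j$ on a trajectory $(\sigma(t),\beta(t))$ is
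\begin{equation}\label{Pj}
\phi_{P_j}(\sigma(t_n))\Big[\chi\Big(\frac{\beta(t_n)}{\eta d_j}\Big)+\int f_j'(t)\,\chi(\beta(t))\ud t\Big].
\end{equation}
Weak-$*$ convergence in $\mathcal A$ implies locally uniform convergence of the flows, so this map is weak-$*$ continuous. We show that the new family satisfies \ref{R1}--\ref{R4} and belongs to $\mathcal A$. The Schauder--Tychonoff theorem then completes the proof.

\bul{The motion of particles.}
Consider a point of level at most $\gamma_{j+1}$. Apply Lemma \ref{L2} to the sum of the layers of index at most $j+10$, Lemma \ref{L1}(b) to the other layers, and Lemma \ref{L1}(a) to the waves. This gives
\begin{equation}\label{law}
|\dot\sigma|\le C\Omega_j,\qquad |\dot\beta-\Gamma(s,t)|\le C_\eta\gamma_j^{1/2},\qquad
\Gamma(s,t)=\frac2\pi\int_{-\infty}^s\sum_i\big(f_i\phi_{P_i}-\nu_i\Omega_i\phi_{N_i}\big)\ud\sigma .
\end{equation}
So levels change by $O(\Omega_j)$ in total. The terms with $f_i=1$ contribute $O(d_j)$ to $\Gamma$. Together with the error in \eqref{law}, they change $\beta$ by $o(d_j)$ over the whole time interval. Apart from these terms, the motion obeys two rules.
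\begin{itemize}
\item[$(-)$] On $[t_k,t_k^*]$, we have $\dot\beta=0$ for $s\le\sigma_{N_k}-\eta d_k$, and $\dot\beta=-\eta d_k\Omega_k$ for $s\ge\sigma_{N_k}+\eta d_k$.
\item[$(+)$] On $[t_k^*,t_{k-1}]$, we have $\dot\beta=0$ for $s\le\sigma_{P_k}-\eta d_k$, and $\dot\beta\ge0$ for $|s-\sigma_{P_k}|\le\eta d_k$. For larger $s$, we have $\dot\beta=3\eta d_k\Omega_k$, except during a time $O(1/\Omega_k)$ at either end. At those times $|\dot\beta|\le4\eta d_k\Omega_k$, and $\dot\beta\ge2\eta d_k\Omega_k$ whenever $f_k=3\Omega_k$.
\end{itemize}
The exceptional times cause displacements $O(\eta d_k)$. Up to such errors, a particle which stays deep enough moves by $-(4-\delta)d_k$ on $[t_k,t_k^*]$, by $d_k$ on $[t_k^*,\tau_k]$, and by $\frac92d_k$ on $[t_k^*,t_{k-1}]$.

\emph{Waves.} Measure depth from $\gamma_j$ in units of $d_j$. Then $N_j$, $P_{j+1}$, $N_{j+1}$, $P_{j+2}$ lie at $-\frac{16}3$, $-\frac{17}3$, $-\frac{13}3$, $-\frac{14}3$. Starting from \ref{R2} and applying the rules in both directions of time, we obtain the table in \ref{R4}.

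At time $t_{j+1}^*$ the wave has depth $-\frac92-\delta$, which is less than that of $N_{j+1}$. It is therefore at rest on $[t_{j+1},t_{j+1}^*]$. Further back in time, $P_{j+2}$ carries it to depth $-\frac{14}3$, where it stays. While the wave is dormant, $N_{j+1}$ can act on it only when $f_{j+1}=3\Omega_{j+1}$, and no other $N_i$ acts on it. So $\Gamma\ge0$ along its trajectories. This proves \ref{R4}.

\emph{The layer $N_j$ up to time $t_j^*+40/\Omega_j$.} On $[t_j,t_j^*]$, its particles with $|\beta|\ge3\eta d_j$ are at rest by $(-)$. So the particles on $\beta=0$ come from the region where the cutoff equals $1$, and the support stays in $|\beta|\le9\eta d_j$.

By $(+)$, the layer lies in $\beta>0$ by time $t_j^*+40/\Omega_j$. In the same way it lies in $\beta<0$ at time $t_j-40/\Omega_j$. Further back, $P_{j+1}$ carries it to depth $\sigma_{P_{j+1}}$, where $\beta=-(\frac13+O(\eta))d_j$, and it stays there. Thus $N_j$ has the required diagonal values, with error at most $C_\eta\Omega_j^2/d_j$ due to the change of level.

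\emph{The layer $P_j$ up to time $t_{j-1}$.} At these levels, particles with $|\beta|\ge3\eta d_j$ move by $o(d_j)$. If $|\beta|\ge4\eta d_j$ at some time, then the bracket in \eqref{Pj} vanishes, because $1+\int f_j'=0$. The same observation gives the diagonal values of $P_{k_0-1}$.

For the other particles, the term $f_{j-1}=1$ in \eqref{law} gives $\dot\beta\ge\eta d_j/2$. A particle on $\beta=0$ at time $t$ therefore has $\chi(\beta)=1$ before $t$, and $\chi(\beta)=0$ after $t+4/(\eta d_j)$. Its bracket equals $f_j(t)+O(\Omega_j^2/\eta d_j)$, as required. The bracket is always bounded by $7\Omega_j$, and it vanishes if $\beta(t_{j-1})\le1$.

\emph{Later times.} We claim that at time $t_{k-1}$ all live layers of index at least $k$ have $\beta>0$ and depth $\sigma_{P_k}+O(\eta d_k)$. Assume this at time $t_k$ for the indices at least $k+1$. Since $\sigma_{P_{k+1}}=\sigma_{N_k}-(\frac13+O(\eta))d_k$, these layers are not reached by $N_k$. On $[t_k,t_k^*]$ they move by $o(d_k)$, with $\dot\beta>0$ because $f_k=1$.

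Then $P_k$ carries them, together with $N_k$, outward to depth $\sigma_{P_k}+O(\eta d_k)$, which $N_{k-1}$ does not reach. The claim follows by induction. By time $\tau_k$ all these layers have depth at most $\sigma_{N_k}-d_k+O(\eta d_k)=\sigma_{N_{k-1}}+O(\eta d_k)$. This proves \ref{R3} and the remaining diagonal conditions.

\bul{Regularity of the layers.}
Let $z$ lie within $Z$-distance $2$ of a new layer of index $j$. By \ref{R3}, it is separated from the active waves. For a point $z'$ of a dormant wave $W_i$ we claim that
\begin{equation}\label{Rb}
R\le\lambda_i^{0.7}.
\end{equation}
Indeed, if the two points are not separated, then $\beta<0$, $|w|\simeq|w'|$, and $d_j=(1+O(\eta))d_i$. Then \ref{R3} gives $h\ge\lambda_i^{-2/3-O(\eta)}|w|$, while $h'\le2\lambda_i^{-6}|w'|$. Now use $|w-w'|\ge h-h'$.

For a dormant wave, $\int|\omega_{W_i}|h'|w'|^{-2}\le Cd_i\lambda_i^{-12}$. For an active wave this integral is at most $Ca_id_i$. By Lemma \ref{L1}(c), the waves therefore contribute $O(1)$ to $\|\nabla V\|_{C^1}$ near $z$.

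Layers of index greater than $j+10$ are live only before $\tau_{j+2}$, when $|\beta|\le d_j/2$ at $z$. For them $R\le C\lambda_j$, and their levels exceed that of $z$ by at least $9d_j$. They also contribute $O(1)$.

By Lemma \ref{L2}, the remaining layers contribute $O(1)$ to $\|\nabla V\|_{C^{1/2}}$ before $t_{j+11}$, and $O(\Omega_j)$ afterwards. The layer is live for a time at most $C_\eta/\Omega_j$ after $t_{j+11}$. Hence
\[
\int\|\nabla V\|_{C^{1/2}}\ud t\le C_\eta
\]
near its trajectories. So the flow between any two times of its life is bounded in $C^{1,1/2}$ by $C_\eta$ there.

In \eqref{Pj}, the function $\chi(\beta(t))$ is locally constant outside a time interval of length $C_\eta/d_j$. All the defining formulas therefore give $\|\nabla\omega_c\|_{C^{1/2}}\le C_\eta\Omega_j^2/d_j\le\gamma_j^{-1/2}$. The new family belongs to $\mathcal A$.
\end{proof}

\section{Proof of Proposition \ref{P2}}\label{sec3}
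We work on $I_k$ and drop the index $k$ from $\gamma,d,\lambda,a,E$. Put $\rho=e^{-\gamma}$ and $\theta=\theta_{k+1}$. We write $X\lesssim Y$ for $X\le\lambda^{C\eta}Y$, and $X\approx Y$ if also $Y\lesssim X$. Powers of $\gamma$ are $\approx1$. Note that $\gamma|I_k|=o(d)$ and $a=\lambda^{-1.494}$.

The \emph{defect} of a component is $V[\tilde\omega_c-\omega_c]$, where $\omega_c=0$ if $c$ is old. Thus $\dot\zeta$ is the increment of the reference field from $Z$ to $\tilde Z$, plus the sum of all defects at $\tilde Z$. We use two elementary facts. For a live layer of index $j$,
\begin{equation}\label{f1}
\|\tilde\omega_c-\omega_c\|_\infty\le C\gamma_j^{-1/2}\sup|\zeta| .
\end{equation}
On the support of $\tilde\omega_c$ this follows from \ref{R1}. By Brouwer's theorem, any other point of the support of $\omega_c$ lies within $\sup|\zeta|$ of its boundary, so \eqref{f1} holds there too.

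Next, let $u$ and $\tilde u$ be the velocities generated by a live wave $W_j$ in the two flows, and let $\xi=\sup|\tilde z-z|$ over its particles. The Lagrangian form of the log-Lipschitz estimate \cite[Chapter 2]{MP} gives
\begin{equation}\label{f2}
|\tilde u(\tilde z)-u(z)|\le Ca_j\xi\log(e/\xi)\le Ca_j\gamma(\xi+e^{-20\gamma}).
\end{equation}
All points considered below have $\min(x,y)\ge e^{-3\gamma}$. Velocities of size $\gamma e^{-20\gamma}$ are therefore negligible, and we omit them.

\bul{Estimates for the defects.}
We argue by continuity. Assume that up to the present time $E\le\lambda^{-1}$, that $|\zeta|\le1$ on the active waves, and that the old waves and old layers lie in
\begin{equation}\label{ceil}
\sigma\ge\gamma_{k+2-2\delta}\qquad\text{and}\qquad\sigma\ge\gamma_{k+3-\delta},
\end{equation}
respectively. By $(\mathrm S_{k+1})$ this holds strictly at $\tau_{k+1}$, where $E\le\lambda^{-1-\eta}$. By \ref{R3} and \ref{R4}, distinct live waves are separated from one another, and the active waves are separated from the live layers.

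\emph{Old components.} The old waves are bounded by $a$, and the old layers of index less than $2k$ by $Ck^2$. The other old layers generate a velocity at most $\sum_{j\ge2k}C\Omega_je^{-\gamma_j/2}\le e^{-20\gamma}$. By Lemma \ref{L1}(a),(b), the old defects are at most $\lambda^{-1.3}\varpi_c$ on a live layer $c$. By Lemma \ref{L1}(b), their velocity satisfies
\begin{equation}\label{old}
\frac{|u|}{\min(x,y)}\le\begin{cases}\lambda^{-5.4}&\text{on }W_{k+1},\\ \lambda^{-9.4}\varpi_{W_j}&\text{on }W_j,\ j\le k.\end{cases}
\end{equation}

\emph{Active waves.} We bound the fields of $\omega_c$ and $\tilde\omega_c$ separately. By Lemma \ref{L1}, they are $\lesssim a\varpi_{c'}$ on a live layer $c'$, and $\lesssim ae^{-4(\gamma-s)}$ at a point of depth $s$ of a dormant wave.

\emph{Dormant waves.} Let $s_i$ be the depth of a dormant wave $W_i$. We write its defect as an integral over particles and use Lemma \ref{L1}(c) with $l=1$, together with \eqref{Rb}. At a point of depth $s$ of another live component, the defect is at most
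\begin{equation}\label{dorm}
a_i\,m\,\lambda_i^{3.5+O(\eta)}e^{-4(\gamma_i-\min(s,s_i))}\le E\lambda_i^{-1}e^{-3.9(\gamma-\min(s,s_i))}.
\end{equation}

\emph{Live layers.} Use \eqref{f1}. On a layer $c$, apply Lemma \ref{L1}(a) to the layers $c'$ with $\sigma_{c'}\le\sigma_c$, and Lemma \ref{L1}(b) to the others. Since $3.9<4$, the sum of their defects is at most $C_\eta\gamma^{1/2}E\varpi_c$.

At a point of depth $s$ of a dormant wave $W_j$, apply Lemma \ref{L1}(a) to the layers with $\sigma_{c'}\le s+0.6d_j$. The others are separated from this point by \ref{R3}, so Lemma \ref{L1}(c) applies to them. The total is at most
\begin{equation}\label{lay}
C_\eta\gamma^{1/2}E\,\lambda_j^{2.4}e^{-3.9(\gamma-s)}.
\end{equation}

On the active waves, Lemma \ref{L1}(c) and \ref{R3} bound the defects of the live layers by $\lambda^{-20}$. Adding \eqref{dorm}, where $s_i\le\gamma-(\frac92-O(\eta))d$, we obtain:
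\begin{equation}\label{outer}
\text{on the active waves, the defects of the live layers and dormant waves sum to at most }\lambda^{-18}.
\end{equation}

\bul{Estimates for the layers and the dormant waves.}
Near a live layer, the reference field of the layers and dormant waves has Lipschitz constant $O(\Omega_k)$, by Lemmas \ref{L1}, \ref{L2} and \eqref{Rb}. Hence $|\dot\zeta|\le(C_\eta\gamma E+\lambda^{-1.2})\varpi_c$ on a layer $c$.

On a dormant wave $W_j$, we differentiate $|\zeta_1|+\frac yx|\zeta_2|$. By \ref{R4}, $\frac{\mathrm d}{\mathrm dt}\frac yx\le\gamma\frac yx$. The reference field of the layers and the other dormant waves satisfies $|\nabla V|\le C\Omega_k$ and $|D_xV_2|\le C\Omega_kx/y$. By \eqref{f2}, self-interaction contributes at most $Ca_j\lambda_j^{O(\eta)}\gamma m\le\gamma m$.

The remaining terms are bounded by \eqref{old}--\eqref{lay} and the estimate for the active waves. In using them, note that $|\beta|\ge(\frac72-O(\eta))d_j$ gives
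\[
\frac yx\,e^{-3.9(\gamma-s)}\le\lambda_j^{-6.6}\varpi_{W_j}.
\]
Altogether the derivative is at most $(C_\eta\gamma E+\lambda^{-1.2})\lambda_j^{-4}\varpi_{W_j}$. Gronwall's inequality now yields
\[
E\le e^{o(d)}(\lambda^{-1-\eta}+\lambda^{-1.2})<\lambda^{-1}.
\]

Next consider a particle of minimal level among the old layers, or among the old waves. Suppose that this level is close to its bound in \eqref{ceil}. Lemma \ref{L2}, Lemma \ref{L1}(a),(b) and \eqref{f1} give $|\dot\sigma|\le C_\eta\gamma^{1/2}$ for this particle in the flow of $\tilde\omega$. So the minimal levels decrease by $o(d)$ at most, and \eqref{ceil} is improved.

Finally, let $\dot b(t)(1,-1)$ be the value at the origin of the reference field of the layers and dormant waves. Then $|\dot b|\le C\gamma\Omega_k$. For an active wave, let $V^\circ$ be the reference field of all other live components, minus $\dot b(1,-1)$. The layers are at least $(\frac43-O(\eta))d$ shallower than the wave. So Lemma \ref{L1}(c) gives, near the wave,
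\begin{equation}\label{Vo}
|V^\circ|\lesssim a,\qquad |D_xV^\circ|\lesssim a\,x^2/|z|^2,\qquad |D_yV^\circ|\lesssim a\,y^2/|z|^2 .
\end{equation}
The wave's own field and all defects are also $\lesssim a$. Hence $|\dot\zeta|\lesssim a$, which improves the last assumption. All the assumptions therefore hold on $I_k$, and parts (i) and (iii) of $(\mathrm S_k)$ follow.

\bul{Equations for the active waves.}
By \eqref{Vo}, the reference particles of an active wave follow the \emph{linear flow} $\dot Z=\dot b(1,-1)$, up to an error $\lesssim a$. Put
\[
A(t)=\lambda^8e^{-2(b(t)-b(t_k^*))},\qquad A_{W_k}=A,\qquad A_{W_{k+1}}=\lambda^{-1-2\delta}A .
\]
By \ref{R2} and \ref{R4}, we have $y/x\approx A_c$ and $xy\approx\rho_c^2$ on an active wave $c$, where $\rho_{W_k}=\rho$ and $\rho_{W_{k+1}}=\rho/\lambda$. Divide $I_k$ at $t_k$ and $t_k^*$ into phases I, II, III. Up to factors $\approx1$, the function $A$ decreases from $\lambda^{7+2\delta}$ to $\lambda^{2\delta}$ in phase I, increases to $\lambda^8$ in phase II, and decreases to $\lambda^6$ in phase III.

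For an active wave $c$, let $F$ be the sum of the defects of all other components at $\tilde Z$. Put $\|F\|=\sup(|F_1|+A_c|F_2|)$. From \eqref{f2} and \eqref{Vo},
\begin{equation}\label{sys}
|\dot\zeta_1-F_1|\lesssim a\,m,\qquad |\dot\zeta_2-F_2|\lesssim a\,m/A_c .
\end{equation}
We integrate over one phase, starting at time $t_0$, and absorb the terms containing $a$. This gives
\begin{equation}\label{ph}
m\lesssim m(t_0)+\sup\|F\|\quad\text{in phases I, III},\qquad \frac m{A_c}\lesssim\frac m{A_c}(t_0)+\sup\frac{\|F\|}{A_c}\quad\text{in phase II}.
\end{equation}

Write $(\Delta x,\Delta y)=z-z'$ and $r=|z-z'|$. After symmetrization, self-interaction contributes
\[
\frac1{16\pi}\iint_{\bbR^2\times\bbR^2}\omega_c\,\omega_c'\,\frac{\Delta x^2-\Delta y^2}{r^2}
\]
to the time derivative of $\int\omega_c\,xy$. A displacement of size $\xi$ changes this kernel by at most $C\min(1,\xi/r)$. Moreover $\iint r^{-1}\lesssim\rho_c^2\min(x,y)$ over the wave, and $\xi\min(x,y)\lesssim\rho_c^2\sup|\zeta|$. The linear flow preserves $xy$. Using \eqref{Vo}, we conclude that the moment $Q$ of either active wave satisfies
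\begin{equation}\label{Q}
|\dot Q|\lesssim a\rho_c^4\,(a\sup|\zeta|+\sup|F|).
\end{equation}

\bul{The field emitted by $W_{k+1}$.}
By Lemma \ref{L1}(c), the defect of $W_{k+1}$ on $W_k$ is always $\lesssim a\lambda^{-4}A^{-2}$. With \eqref{old} and \eqref{outer}, this gives $\|F\|\lesssim\lambda^{-5.4}$ on $W_k$. By $(\mathrm S_{k+1})$, $W_k$ starts with $m\le\lambda^{-8.9}$. So \eqref{ph} gives $m\lesssim\lambda^{-5.4}A$ on $W_k$ in phases I and II.

The defect of $W_k$ on $W_{k+1}$ is therefore $\lesssim amA^{-2}\lesssim\lambda^{-6.8}/A$ in these phases. Thus $\|F\|\lesssim\lambda^{-5.4}$ and $|F|\lesssim\lambda^{-4.4}$ on $W_{k+1}$.

Put $\epsilon=\lambda^{-5/2+7\delta}$. By $(\mathrm S_{k+1})$ and \eqref{ph}, the wave $W_{k+1}$ has $m\lesssim\epsilon$ in phase I and $m\lesssim\epsilon A$ in phase II. In both phases $m/A_{W_{k+1}}\lesssim\lambda^{1+2\delta}\epsilon$. Then \eqref{sys} and \eqref{Q} show that, in phases I and II,
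\begin{equation}\label{em}
|\zeta(t)-\zeta(\tau_{k+1})|\lesssim\lambda^{-2.9}A,\qquad |\zeta|\lesssim\epsilon A,\qquad |Q_{k+1}|\lesssim a\rho^4\lambda^{-7.9}A .
\end{equation}

For $|w'|\le|w|/2$, expansion of the Green's function shows that the stream function of $f$ is
\[
\frac2\pi\im(z^{-2})\int fxy+\frac2\pi\im(z^{-4})\int f\,(x^3y-xy^3)+\frac1\pi\sum_{l\ge3}\frac{\im(w^{-l})}l\int f\im(w'^l).
\]
We apply this to $f=\tilde\omega_{W_{k+1}}-\omega_{W_{k+1}}$ at a point of $W_k$. There $|w|\approx\rho^2A$ and $|w'|/|w|\lesssim\lambda^{-1}$. By \eqref{em}, the contributions to $V$ are as follows:
\begin{itemize}
\item the moment $Q_{k+1}$ contributes $\lesssim a\lambda^{-7.9}/A$;
\item the moment of $xy^3$ contributes $\lesssim a\epsilon\lambda^{-7}/A$;
\item the terms with $l\ge3$ contribute $\lesssim a\epsilon\lambda^{-6}/A$, because $|\nabla\im(w'^l)|\le Cl^2h'|w'|^{l-1}$.
\end{itemize}
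For the remaining moment, the linear flow multiplies $x^3y$ by $A(\tau_{k+1})/A(t)$. So \eqref{em} and the definition of $\theta$ give
\[
|J_{k+1}(t)-\theta c_1\rho^6/A|\lesssim a\rho^6\lambda^{-7.89},\qquad c_1\approx\lambda^{-9+8\delta},
\]
where $c_1>0$ depends only on the reference flow. The error contributes $\lesssim a\lambda^{-7.89}A^{-3}$ to $V$.

Let $V^\sharp$ be the field with stream function $\frac2\pi c_1\rho^6A^{-1}\im(z^{-4})$. Adding \eqref{old} and \eqref{outer}, we have shown that on $W_k$
\begin{equation}\label{F}
\|F-\theta V^\sharp\|\lesssim\lambda^{-9.3},\qquad |V^\sharp|+|\nabla V^\sharp|\lesssim\lambda^{-9+8\delta}A^{-4}.
\end{equation}
This also holds in phase III, where $A\gtrsim\lambda^6$ and the bound $a\lambda^{-4}A^{-2}$ suffices. Furthermore $y\ge2x$ on $W_k$. With $\vartheta=\arg z$, this gives $\sin6\vartheta\simeq x/y$, and hence
\begin{equation}\label{sign}
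-D_xV_2^\sharp=\frac{40}\pi c_1\rho^6A^{-1}\frac xy\,\frac{\sin6\vartheta}{|z|^6}\approx\lambda^{-9+8\delta}A^{-6}.
\end{equation}

\bul{The displacement of $W_k$.}
From now on we consider only $W_k$. By \eqref{F}, $\|F\|\lesssim\lambda^{-8.9}$. So \eqref{ph} gives $m\lesssim\lambda^{-8.9}A$ in phases I and II, and $m\lesssim\lambda^{-0.9}$ in phase III. By \eqref{sys}, $|\zeta_1|\lesssim a\lambda^{-0.9}$.

In the second inequality of \eqref{sys}, the right side is $\lesssim a\lambda^{-8.9}$ in phases I and II. In phase III it is $\lesssim a^2\lambda^{-6.9}+a\sup|\zeta_2|$. Let $\Xi(t)$ be the integral of $V_2^\sharp$ from $\tau_{k+1}$ to $t$ along the linear trajectory through the particle's reference position at $t_k^*$. Then
\begin{equation}\label{Xi}
|\zeta_2-\theta\Xi|\lesssim\lambda^{-9.3},\qquad |\Xi|+|\nabla\Xi|\lesssim\lambda^{-9},\qquad -D_x\Xi\gtrsim\lambda^{-9-4\delta}\quad\text{for }t\ge t_k+\Omega_k^{-1}.
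\end{equation}
The last bound holds because \eqref{sign} has a fixed sign, and $A\approx\lambda^{2\delta}$ on $[t_k,t_k+\Omega_k^{-1}]$.

Inserting \eqref{Xi} into the first inequality of \eqref{sys}, we get
\begin{equation}\label{mk}
|\zeta_1|\lesssim a\lambda^{-1},\qquad m\lesssim a\lambda^{-1}+\lambda^{-9}A .
\end{equation}
At time $\tau_k$ this gives $m\lesssim\lambda^{-5/2+6\delta}$. By \eqref{Q}, $|Q_k|\lesssim a\rho^4\lambda^{-3.98}$. Part (ii) of $(\mathrm S_k)$ follows.

\bul{The amplification of the signal.}
Put $x_0=\rho A^{-1/2}$, $y_0=\rho A^{1/2}$, and $U=ax_0^4y_0^2$. Self-interaction contributes $\frac18\iint_{\bbR^2\times\bbR^2}\omega\omega'\,\mathsf k$ to the time derivative of $\int\omega\,x^3y$, where
\begin{align*}
\mathsf k&=K(z-z')\cdot\big(3x^2y-3x'^2y',\ x^3-x'^3\big)\\
&=-\frac3{4\pi}(y+y')(x^2-x'^2)\frac{\Delta y}{r^2}+\frac{(x^2+xx'+x'^2)\Delta x^2-\frac32(x^2+x'^2)\Delta y^2}{2\pi r^2}.
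\end{align*}
Let $\mathcal B$ be the difference of these contributions for $\tilde\omega_{W_k}$ and $\omega_{W_k}$. The linear flow contributes $2\dot bJ_k$ to $\dot J_k$, and $\dot U=2\dot bU$. By \eqref{Vo}, \eqref{F} and \eqref{mk}, the other contributions are $\lesssim U\lambda^{-3.9}$. Since $|J_k|\lesssim U\lambda^{-8.9}$ initially,
\begin{equation}\label{JB}
\Big|\theta_k-c_2\lambda^{5/2}\int_{I_k}\frac{\mathcal B}U\ud t\Big|\lesssim\lambda^{-1.4},\qquad c_2:=\frac{\lambda^6}{A(\tau_k)}\approx1 .
\end{equation}

Put $\mathsf w=-\frac3{4\pi}(y+y')(x^2-x'^2)\,\partial_{\Delta y}(\Delta y/r^2)$. For $|x|,|x'|\le Cx_0$ and $|y|,|y'|\le Cy_0$, we have in Cartesian derivatives
\begin{equation}\label{kb}
\begin{gathered}
|\mathsf k|+r|\nabla\mathsf k|+r^2|\nabla^2_{y,y'}\mathsf k|\le Cx_0y_0,\qquad|\mathsf w|\le Cx_0y_0|\Delta x|/r^2,\\
|\partial_y\mathsf k-\mathsf w|+|\partial_{y'}\mathsf k+\mathsf w|\le Cx_0^2/r .
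\end{gathered}
\end{equation}
Over the wave and its images, $\iint r^{-1}\lesssim x_0^2y_0$ in either flow. Also $\xi\le Cx_0m$. Hence $|\mathcal B|\lesssim aUm$.

Let $I^*=[t_k^*-0.15/(\eta\Omega_k),\,t_k^*+0.05/(\eta\Omega_k)]$. Outside $I^*$ we have $A\lesssim\lambda^{7.7}$, so \eqref{mk} gives $|\mathcal B|\lesssim aU\lambda^{-1.3}$.

On $I^*$ we have $A\gtrsim\lambda^{7.7}$ and $m\lesssim\lambda^{-1}$. There we simplify $\mathcal B$ in five steps. Each error follows from \eqref{kb} and is stated in units of $aU$.
\begin{enumerate}[label=(\arabic*)]
\item Discard the displacement in $x$. The error is $\lesssim\sup|\zeta_1|\lesssim a\lambda^{-1}$.
\item Linearize in the displacement $\tilde y-y$. The remainder in the kernel is at most $Cx_0y_0\min(\xi/r,\xi^2/r^2)$, so the error is $\lesssim m^2$.
\item Replace $(\partial_y\mathsf k,\partial_{y'}\mathsf k)$ by $(\mathsf w,-\mathsf w)$, discard the pairs with $yy'<0$, and replace $\tilde y-y$ by $\theta y\Xi$. By \eqref{Xi}, the error is $\lesssim m/A+A\lambda^{-9.3}$.
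\item Replace the reference positions by those of the linear flow from time $t_k^*$. Each coordinate changes by a relative amount $\lesssim a$. For the separation $z-z'$, \eqref{Vo} and the log-Lipschitz estimate give
\[
\big|\tfrac{\mathrm d}{\mathrm dt}(z-z')-\dot b\,(\Delta x,-\Delta y)\big|\lesssim ar\qquad\text{as long as }r\ge e^{-20\gamma}.
\]
Closer pairs contribute negligibly. On $I^*$ we have $e^{|b-b(t_k^*)|}\lesssim\lambda^{0.15}$, so the separation changes by a relative amount $\lesssim a\lambda^{0.6}$. The error is $\lesssim\lambda^{-1.8}$.
\item The wave is now $a\,g(x/x_0)g(y/y_0)\cos(y/\ell)$, with $\ell=y_0\lambda^{-8}$. Replace $y'$ by $y$ in the factors $g(y'/y_0)$, $y+y'$ and $y'\Xi(x',y')$, and extend the integral in $\Delta y$ to $\bbR$. Since $|\mathsf w||\Delta y|/y_0\le Cx_0^2/r$, the error is $\lesssim\lambda^{-1}/A$.
\end{enumerate}
All these errors are $\lesssim\lambda^{-1.3}$. The function $\partial_{\Delta y}(\Delta y/r^2)$ is even in $\Delta y$, and
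\[
\int_\bbR\partial_{\Delta y}\Big(\frac{\Delta y}{r^2}\Big)\cos\frac{\Delta y}\ell\ud\Delta y=\frac\pi\ell\,e^{-|\Delta x|/\ell}.
\]
The wave is odd in $x$, while $\Xi$ is even. We conclude that $|\mathcal B-\theta\mathcal G|\lesssim aU\lambda^{-1.3}$ on $I^*$, where
\begin{align*}
\mathcal G=\frac{3a^2}{4\ell}\int_0^\infty y^2g\Big(\frac y{y_0}\Big)^2\cos^2\frac y\ell\iint_{x,x'>0}&g\Big(\frac x{x_0}\Big)g\Big(\frac{x'}{x_0}\Big)(x^2-x'^2)\big(\Xi(x',y)-\Xi(x,y)\big)\\
&\times\big(e^{-|x-x'|/\ell}-e^{-(x+x')/\ell}\big)\ud x\ud x'\ud y .
\end{align*}

By \eqref{Xi}, $\Xi$ is decreasing in $x$, so the integrand is nonnegative. On a time interval of length at least $1/(C\gamma\Omega_k)$ around $t_k^*$, we have $|b-b(t_k^*)|\le1$. There $\ell\simeq x_0$, and $\mathcal G\gtrsim aUA\lambda^{-9-4\delta}$ with $A\simeq\lambda^8$. Therefore
\[
G_k:=c_2\lambda^{5/2}\int_{I^*}\frac{\mathcal G}U\ud t\gtrsim\lambda^{5/2}\,a\,\lambda^{-1-4\delta}=\lambda^{2\delta}.
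\]
This number depends only on the reference flow. By \eqref{JB}, $|\theta_k-G_k\theta|\lesssim a\lambda^{1.2}\le\lambda^{-1/4}$. Since $\eta\ll\delta$ and $k_0$ is large, we obtain $G_k\ge2$ and $|\theta_k-G_k\theta|\le1$. This proves Proposition \ref{P2}.\qed

\appendix
\section{Appendix}
\begin{proof}[Proof of Theorem \ref{T3}]
Let $u,v$ be the velocities of $q_1,q_2$. Put $\nu=1-\alpha/2\in[\frac12,1]$, $q=q_1-q_2$, and $\Psi=(-\Delta)^{-\nu}q$. The fields $u$, $v$ and $\nabla\Psi$ are bounded in $L^3$, and $\partial_tq=-\nabla\cdot(uq+(u-v)q_2)$. Since $u-v=-\nabla^\perp\Psi$ is orthogonal to $\nabla\Psi$, mollification shows that $\mathcal E=\|\Psi\|_{\dot H^\nu}^2$ is finite and satisfies
\[
\mathcal E(t)=2\int_0^t\!\!\int_{\bbR^2}q\,u\cdot\nabla\Psi .
\]

Let $u_\varepsilon$ be the mollification of $u$ at scale $\varepsilon\le1$. Then $|u-u_\varepsilon|\le\mu(\varepsilon)$ and $|\nabla u_\varepsilon|\le C\mu(\varepsilon)/\varepsilon$. For $\nu<1$, integration by parts in the Gagliardo form gives
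\[
\int_{\bbR^2}(-\Delta)^\nu\Psi\;u_\varepsilon\cdot\nabla\Psi=c_\nu\iint|\Psi(z)-\Psi(z')|^2\,\frac{(u_\varepsilon(z)-u_\varepsilon(z'))\cdot(z-z')}{|z-z'|^{4+2\nu}} .
\]
This holds first for Schwartz functions, and then by density in $\dot H^\nu\cap\dot H^{2\nu}$. For $\nu=1$, the left side equals $\int\nabla\Psi\cdot(\nabla u_\varepsilon)\nabla\Psi$. In both cases it is at most $C_\nu\mathcal E\mu(\varepsilon)/\varepsilon$.

Since $q$ is bounded in $L^2$, interpolation gives $\|\nabla\Psi\|_{L^2}\le M\mathcal E^{1-1/(2\nu)}$, with $M$ depending on the solutions. Hence
\[
\dot{\mathcal E}\le M'\mu(\varepsilon)\big(\mathcal E/\varepsilon+\mathcal E^{1-1/(2\nu)}\big).
\]
Choosing $\varepsilon=\mathcal E^{1/(2\nu)}$ gives $\dot\varepsilon\le M''\mu(\varepsilon)$ whenever $0<\varepsilon\le1$. As $\varepsilon(0)=0$, the Osgood condition forces $\mathcal E\equiv0$.
\end{proof}

\end{document}
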